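\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\Px}{\mathsf{P}}
\newcommand{\dimo}{\noindent{\bf Proof.\ }}
\newcommand{\fine}{\hfill (q.e.d.)\medskip}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

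\begin{document}

\title{\bf CUTOFF FOR DETAILED BALANCE QUANTUM MARKOV SEMIGROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\rho$ be the Gibbs state of a translation invariant, finite range
Hamiltonian on a torus of $n$ quantum spins, and let $\T$ be a quasi-local
quantum Markov semigroup equal to its symmetric dual with respect to $\rho$.
Under a local mixing condition we prove that $\T$ has cutoff: the worst-case
distance from $\rho$ falls from $1$ to $0$ at time $(\log n)/(2\lambda)$, within
a window $(\log\log n)^{O(1)}$, where $\lambda$ is the limit of the spectral
gaps. The interactions need not commute and the initial state may be entangled.
We verify the condition for the Gaussian Gibbs samplers of Chen, Kastoryano and
Gily\'en and of Ding, Li and Lin, at every temperature in dimension one and at
high temperature in every dimension. This gives a quantum version of the theorem
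of Lubetzky and Sly.
\end{abstract}

\noindent
{\small Keywords: quantum detailed balance, quantum Markov semigroup, Gibbs
sampler, mixing time, cutoff.}

\section{Introduction}

The approach of an open quantum system to its Gibbs state $\rho$ is described by
a Quantum Markov Semigroup (QMS) $\T$, with generator
$\Ll(a)=G^*a+\sum_kL_k^*aL_k+aG$. Fagnola and Umanit\`a \cite{FU} studied
detailed balance by comparing this representation with that of the dual semigroup
for the scalar product $\langle a,b\rangle=\tr(\rho^{1/2}a^*\rho^{1/2}b)$. This
{\em symmetric dual} is always a QMS. They showed that its operators are
$\rho^{1/2}G^*\rho^{-1/2}$ and $\rho^{1/2}L_k^*\rho^{-1/2}$, so that self-duality
is reduced to the relations
\begin{equation}\label{eq-FU}
\rho^{1/2}G^*=G\rho^{1/2},\qquad
\rho^{1/2}L_k^*=\sum_ju_{kj}L_j\rho^{1/2},\qquad (u_{kj})\ \hbox{unitary}.
\end{equation}
For a lattice Hamiltonian these relations have quasi-local solutions even if the
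interactions do not commute (Chen, Kastoryano and Gily\'en \cite{CKG}, Ding, Li
and Lin \cite{DLL}). Such Gibbs samplers are the quantum counterparts of Glauber
dynamics.

Much is now known about their speed of convergence on $n$ spins. Rouz\'e, Stilck
Fran\c ca and Alhambra \cite{RFA} proved mixing in time $O(\log n)$ at high
temperature. Bergamaschi and Chen \cite{BC} found a uniform spectral gap for
chains at every temperature, and rapid mixing of several samplers for chains
followed in Refs.~\cite{CPS,CD,Kim,RF}. More recently, Chen, Ding and Lu
\cite{CDL} proved size-independent logarithmic Sobolev inequalities in both
regimes; see Gao, Guo and Wang \cite{GGW} for a complete modified inequality for
chains.

These results bound the mixing time up to a constant factor, at best. For the
Ising model, Lubetzky and Sly \cite{LS} found the exact constant and proved that
convergence occurs abruptly, a phenomenon called {\em cutoff}. Kastoryano, Reeb
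and Wolf \cite{KRW} introduced cutoff for QMSs and treated tensor products and
sums of commuting generators. To our knowledge, neither cutoff nor the leading
constant has been established for Gibbs samplers of general interacting quantum
spins.

Here we solve both problems. Theorem \ref{th-cutoff} shows that, under a local
mixing condition, the spectral gaps converge to some $\lambda\in(0,\infty)$ and
the mixing time at any fixed precision in $(0,1)$ is
\[
\frac{\log n}{2\lambda}+O\big((\log\log n)^{C}\big).
\]
Theorems \ref{th-high} and \ref{th-chain} verify the condition for the Gaussian
samplers of Refs.~\cite{CKG,DLL}, at high temperature in all dimensions and at
all temperatures in dimension one. Davies generators of commuting Hamiltonians
are covered in the same regimes (Example \ref{ex-Davies}).

The method of Ref.~\cite{FU} is used in two ways. First, the Markov property of
the symmetric dual turns operator norm estimates into estimates on the entropy
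dissipated in a region. Second, since (\ref{eq-FU}) leaves us free to prescribe
the jumps, we can build an auxiliary self-dual generator which resamples whole
blocks. The given semigroup is compared with it through Dirichlet forms only.

Section \ref{sect-classical} recalls the classical argument and explains what
replaces it. Samplers are defined in Section \ref{sect-samplers}. Sections
\ref{sect-dual} and \ref{sect-erase} contain the entropy estimates, and cutoff is
proved in Section \ref{sect-cutoff}. The Gaussian generators are studied in
Section \ref{sect-gauss} and, for chains, in Section \ref{sect-chain}.

\section{Classical cutoff}\label{sect-classical}

Consider $n$ independent copies of a reversible finite Markov chain with spectral
gap $\lambda$. At time $t$ each copy retains a bias of order $e^{-\lambda t}$.
The total bias can be detected as long as it exceeds the fluctuations, which are
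of order $\sqrt n$. This explains the time $(\log n)/(2\lambda)$.

Lubetzky and Sly reduce the Ising model with strong spatial mixing to this
situation. They condition on the last random updates and show that the final
configuration then depends only on small, well separated clusters of spins. On
these clusters the dynamics is almost a product, and a logarithmic Sobolev
inequality controls each factor.

Two difficulties appear in the quantum case. There is no sequence of random
updates to condition on, and the initial state may entangle the factors. We deal
with the first by cutting the torus into boxes along thin corridors. For a
suitable position, the corridors carry only a small fraction of the Dirichlet
form, and we show that this fraction controls the entropy lost by erasing them.
Hence, once the boxes are jointly close to equilibrium, the remaining entropy
must disappear very fast. We deal with entanglement by an estimate on
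eigenvectors which is multiplicative under tensor products.

\section{Quantum Gibbs samplers}\label{sect-samplers}

Let $\Lambda=\Lambda_N=(\mathbb Z/N\mathbb Z)^d$, with the $\ell^\infty$ distance
$|x-y|$, and let $n=N^d$. We write $X^r$ for the set of sites within distance $r$
of $X$, and $B(x,r)=\{x\}^r$. Each site carries $\mathbb C^q$, $q\ge2$. The
algebra of $X$ is $\A_X$, and $\A=\A_\Lambda$. The Hamiltonian is $H=\sum_xh_x$,
where the $h_x\in\A_{B(x,r_0)}$ are the translates of a fixed self-adjoint
operator. We denote by $H_X$ the sum of the $h_x$ with $B(x,r_0)\subseteq X$, and
put $\rho=\rho_N=e^{-\beta H}/\tr e^{-\beta H}$. Positive constants $C,c$ do not
depend on $N$ and may change from line to line, and $N$ is always large. Note
that $\|\log\rho\|\le Cn$.

States are identified with density matrices, $\omega(a)=\tr(\omega a)$. Besides
the operator norm $\|\cdot\|$ and the trace norm $\|\cdot\|_{\rm tr}$ we use
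\[
\|a\|_p=\big(\tr|\rho^{1/2p}a\rho^{1/2p}|^p\big)^{1/p}.
\]
For self-adjoint $a$ we have $\|a\|_2^2=\langle a,a\rangle\le\rho(a^2)$. To a
state $\omega$ we associate
\[
f_\omega=\rho^{-1/2}\omega\rho^{-1/2},\qquad
a_\omega=\rho^{-1/4}\omega^{1/2}\rho^{-1/4},\qquad
F(\omega)=D(\omega\|\rho)=\omega(\log\omega-\log\rho).
\]
Thus $\langle f_\omega,b\rangle=\omega(b)$ and $\|a_\omega\|_2=1$.

A {\em Markov map} is a unital completely positive map $\Phi$, and its predual
$\Phi_*$ is a {\em channel}. If $\Phi$ preserves $\rho$, its adjoint for
$\langle\cdot,\cdot\rangle$ is
\begin{equation}\label{eq-dual}
\Phi'(a)=\rho^{-1/2}\Phi_*(\rho^{1/2}a\rho^{1/2})\rho^{-1/2},
\end{equation}
which is again a Markov map. A linear map {\em acts on} $X$ if it is the tensor
product of a map on $\A_X$ and the identity.

\begin{definition}\label{def-sampler}
A {\em sampler} is a family $(\Ll_x)_{x\in\Lambda}$ of generators of QMSs on
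$\A$, given for every large $N$, such that:
\begin{enumerate}
\item each $\Ll_x$ is self-adjoint for $\langle\cdot,\cdot\rangle$ and
$\|\Ll_x\|_\cb\le C$;
\item for each integer $r\ge0$ there is a generator $\Ll_{x,r}$ of a QMS, acting
on $B(x,r)$, with $\|\Ll_x-\Ll_{x,r}\|_\cb\le Ce^{-cr}$.
\end{enumerate}
It is {\em homogeneous} if, for $r\le N/4$, the $\Ll_{x,r}$ are the translates of
a map depending only on $r$.
\end{definition}

We write $\Ll^V=\sum_{x\in V}\Ll_x$ and $\T^V_t=\exp(t\Ll^V)$, and omit $V$ when
$V=\Lambda$. Let $\Ex_X$ be the normalised partial trace over $X$, regarded as a
map on $\A$. Put $\partial_x=\id-\Ex_{\{x\}}$ and
$\delta_x(a)=\|\partial_xa\|$. In inequalities involving $\delta_x$, the operator
$a$ may belong to $\A\otimes M_k(\mathbb C)$ for any $k$. Telescoping gives
$\|a-\Ex_Xa\|\le\sum_{z\in X}\delta_z(a)$. Consequently
\begin{equation}\label{eq-osc}
\|\N(a)\|\le\|\N\|_\cb\sum_{z\in X}\delta_z(a)
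\qquad\hbox{if $\N$ acts on $X$ and $\N(1)=0$}.
\end{equation}

\begin{definition}
A sampler is {\em locally mixing} if, for all $V\subseteq\Lambda$, $x\in\Lambda$
and $t\ge0$,
\begin{equation}\label{eq-mix}
\|\partial_x\T_t^V\|_\cb\le C\big(e^{-ct}+e^{-c\dist(x,\Lambda\setminus V)}\big).
\end{equation}
\end{definition}

We shall need a standard bound on the speed of propagation.

\begin{lemma}\label{lem-prop}
Every sampler satisfies
\[
\|\Ll_y(a)\|\le C\sum_ze^{-c|y-z|}\delta_z(a),\qquad
\delta_x(\T^V_ta)\le\sum_ze^{Ct-c|x-z|}\delta_z(a).
\]
\end{lemma}

\dimo Write $\Ll_y=\Ll_{y,0}+\sum_{r\ge1}(\Ll_{y,r}-\Ll_{y,r-1})$ and apply
(\ref{eq-osc}) to each term. This gives the first inequality. The terms with
$r<|x-y|$ commute with $\partial_x$, so we also get
$\sum_y\|[\partial_x,\Ll_y]a\|\le\sum_zc_{xz}\delta_z(a)$ with
$c_{xz}=Ce^{-c|x-z|}$. For $a_t=\T^V_ta$, the derivative of $\partial_xa_t$ is
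$\Ll^V\partial_xa_t+[\partial_x,\Ll^V]a_t$. Since $\T^V$ is contractive,
\[
\delta_x(a_t)\le\delta_x(a)+\int_0^t\sum_zc_{xz}\delta_z(a_u)\,du .
\]
Iterate this inequality and use $\sum_zc_{xz}e^{c|x-z|/2}\le C$. \fine

Until the end of Section \ref{sect-cutoff} we assume the following.

\medskip\noindent
{\bf (H)} {\em $(\Ll_x)$ is a homogeneous sampler, and there is a locally mixing
sampler $(\K_x)$ for the same Gibbs states such that
$-\langle a,\K a\rangle\le-C\langle a,\Ll a\rangle$ for all $a\in\A$.}

\medskip\noindent
The choice $\K=\Ll$ is allowed. We put
\[
\R^V_t=\exp(t\K^V),\qquad\D^V(a)=-\langle a,\K^Va\rangle,\qquad
\E(a)=-\langle a,\Ll a\rangle,\qquad\omega_t=\T_{*t}\omega .
\]
The form $\D^V$ is a sum of non-negative terms indexed by $V$. Averaging over
translations, we see that for every $a$ and $V$ there is $y\in\Lambda$ with
\begin{equation}\label{eq-average}
\D^{V+y}(a)\le C\,\frac{|V|}{n}\,\E(a).
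\end{equation}
Let $\lambda_N$ be the minimum of $\E(a)$ for $\rho(a)=0$ and $\|a\|_2=1$.

\begin{lemma}\label{lem-gap}
We have $c\le\lambda_N\le C$.
\end{lemma}

\dimo By (\ref{eq-mix}), $\|(\id-\Ex_\Lambda)\R_t\|\le Cne^{-ct}$ for all $t$.
So every non-scalar eigenvector of $-\K$ has eigenvalue at least $c$, and (H)
gives the lower bound.

Let $e_1,e_2$ be orthonormal eigenvectors of a one-site marginal of $\rho$, the
first with the largest eigenvalue. The operator
$a=|e_1\rangle\langle e_2|+|e_2\rangle\langle e_1|$ has $\rho(a)=0$ and
$\rho(a^2)\ge1/q$. Jensen's inequality in an eigenbasis of $\rho$ gives
\[
\|a\|_2^2\ge\rho(a^2)\exp\Big(-\frac{\beta\rho(a[H,a])}{2\rho(a^2)}\Big)\ge c .
\]
On the other hand $\E(a)\le\|\Ll a\|\le C$ by Lemma \ref{lem-prop}. \fine

We fix the time and length scales
\[
s=(\log n)^2,\qquad\ell=\lceil(\log n)^3\rceil .
\]
A quantity is {\em negligible}, and is denoted by $\varepsilon_n$, if it is
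$O(n^{-k})$ for every $k$, uniformly in the states, sets and times under
consideration. Examples are $n^Ce^{-cs}$ and $n^Ce^{Cs-c\ell}$. The sign
$\approx$ means that the difference is negligible, in trace norm for states and
in completely bounded norm for maps on observables.

We use the standard properties of quantum entropies \cite{OP,Tom}: data
processing, convexity of $F$, Pinsker's inequality, and
$F(\omega)\le\log\|f_\omega\|_2^2$. By Fannes' inequality,
$\omega\approx\omega'$ implies $F(\omega)\approx F(\omega')$. Finally, if $S$ is
the von Neumann entropy and $\Psi$ a channel, then $S(\omega)-S(\Psi\omega)$ is
the conditional entropy of the Stinespring environment given the output. Strong
subadditivity therefore yields:

\medskip\noindent
{\bf (S)} {\em $S(\Psi\omega)-S(\omega)$ is convex in $\omega$. If $\Psi$ acts on
$X$, it does not increase when $\omega$ is replaced by its image under a channel
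acting on $\Lambda\setminus X$.}

\section{The symmetric dual and entropy production}\label{sect-dual}

In this section we bound the entropy that a local map can remove by a local
Dirichlet form. Part 1 of the next lemma is an $L_p$-regularity inequality in the
sense of Refs.~\cite{OZ,KT}; sharp inequalities of this kind are due to Wang
\cite{Wang}. We include a proof because we also need the converse estimate in
part 2.

\begin{lemma}\label{lem-harnack}
Let $\G$ generate a QMS with invariant state $\rho$, let $\omega$ be a faithful
state, and put
\[
g(z)=-\tr\big(\omega^{1-z}\rho^{z/2}\,\G(\rho^{-z/2}\omega^z\rho^{-z/2})\,\rho^{z/2}\big),
\]
so that $g(1/2)=-\langle a_\omega,\G a_\omega\rangle$. Then:
\begin{enumerate}
\item $g(z)\ge\min(z,1-z)\,g(1/2)$ for $0<z<1$, and
$-\frac{d}{dt}F(e^{t\G_*}\omega)|_{t=0}\ge g(1/2)$;
\item if $\G=\Phi-\id$ with $\Phi$ a Markov map, then
\[
F(\omega)-F(\Phi_*\omega)\le C\Theta^2g(1/2)^{1/3},\qquad
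\Theta=1+\|\log\omega\|+\|\log\rho\|.
\]
\end{enumerate}
\end{lemma}

\dimo Replace $-\G$ by $e^{t\G}$ in the definition of $g$. The resulting entire
function is bounded on the strip $0\le\Re z\le1$ and equals $1$ for $t=0$. Its
modulus is at most $1$ on $\Re z=0$, because $e^{t\G}$ is contractive. The same
holds on $\Re z=1$: by (\ref{eq-dual}), the map
$b\mapsto\rho^{1/2}e^{t\G}(\rho^{-1/2}b\rho^{-1/2})\rho^{1/2}$ is the predual of
the symmetric dual of $e^{t\G}$, hence a trace norm contraction. The maximum
principle and differentiation at $t=0$ show that $\Re g\ge0$ on the strip.

The function $g$ is real on $[0,1]$, and $z\mapsto\tan(\frac\pi2(z-\frac12))$
maps the strip onto the unit disc. With $u=\min(z,1-z)$, Harnack's inequality and
$\tan(\pi u/2)\ge u$ give
\begin{equation}\label{eq-harnack}
u\,g(1/2)\le g(z)\le u^{-1}g(1/2),\qquad0<z<1 .
\end{equation}
Since $\G(1)=0$, we have $g(0)=0$ and
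\[
g'(0)=-\omega\big(\G(\log\omega-\log\rho)\big)
=-\frac{d}{dt}F(e^{t\G_*}\omega)\Big|_{t=0}.
\]
This proves 1.

In case 2, convexity of $F$ gives $F(\omega)-F(\Phi_*\omega)\le g'(0)$. We have
$|g(z)|\le C$ for $|z|\le1/\Theta$. By Cauchy's estimate and (\ref{eq-harnack}),
\[
g'(0)\le z^{-1}g(z)+C\Theta^2z\le z^{-2}g(1/2)+C\Theta^2z,\qquad0<z\le1/(2\Theta).
\]
Since $g(1/2)\le2$, we can take $z=g(1/2)^{1/3}/(4\Theta)$, or let $z\to0$ if
$g(1/2)=0$. \fine

\begin{proposition}\label{prop-local}
Let $B$ be a ball of radius at most $C\ell$. Let $\Phi$ be a $\rho$-preserving
Markov map with $\Phi\approx\Phi_0$, where $\Phi_0$ is a Markov map acting on
$B$. Then, for every state $\omega$,
\[
F(\omega)-F(\Phi_*\omega)\le(\log n)^C\,\D^{B^\ell}(a_\omega)+\varepsilon_n .
\]
\end{proposition}

\dimo Denote the left-hand side by $\Delta(\omega)$. It is non-negative, and it
is convex by (S). A channel acting on $B$ changes energy and entropy by at most
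$C|B|$, so $\Delta\le C|B|$. Put $\eta=s\D^{B^\ell}(a_\omega)$. We may assume
$\eta\le1/4$, since otherwise the claim follows from $\Delta\le C|B|$.

We first find a nearby state for which $\Delta$ is negligible. Let
$\R=\R_s^{B^\ell}$. By (\ref{eq-mix}), $\R\approx\Ex_B\R$, and therefore
$(\id-\Phi)\R\approx0$. The squared norm of $(\id-\Phi)\R$ for $\|\cdot\|_2$ is
the spectral radius of $\R(\id-\Phi')(\id-\Phi)\R$. This is negligible too,
because $\R$ and $\Phi'$ are Markov maps. The spectral theorem gives
$\|a_\omega-\R a_\omega\|_2^2\le\eta$. Hence
\[
b=\R a_\omega/\|\R a_\omega\|_2
\]
is positive, and $\|b-\Phi b\|_2$ is negligible. Put $\xi=\rho^{1/4}b\rho^{1/4}$.
Then $\xi^2$ is a state with $a_{\xi^2}=b$. Replacing $b$ by
$(b+e^{-n})/\|b+e^{-n}\|_2$ changes this state negligibly and makes
$\Theta\le Cn$. By Lemma \ref{lem-harnack}.2, $\Delta(\xi^2)$ is negligible.

Now decompose, in the real Hilbert--Schmidt space of self-adjoint matrices,
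\[
\omega^{1/2}=\sqrt{1-\epsilon}\,\xi+\sqrt\epsilon\,\xi_1 ,
\]
where $\xi_1$ is a unit vector orthogonal to $\xi$. Here $\epsilon\le\eta$. The
states $\omega_\pm=(\sqrt{1-\epsilon}\,\xi\pm\sqrt\epsilon\,\xi_1)^2$ satisfy
$\omega_+=\omega$ and have average
$\bar\omega=(1-\epsilon)\xi^2+\epsilon\xi_1^2$. The vectors
$\sqrt{1-\epsilon}\,\xi\pm\sqrt\epsilon\,\xi_1$ purify them, and the average of
these two pure states has eigenvalues $\epsilon$ and $1-\epsilon$. By data
processing,
\[
\chi:=\tfrac12\sum_\pm D(\omega_\pm\|\bar\omega)
\le-\epsilon\log\epsilon-(1-\epsilon)\log(1-\epsilon)\le(s+1)\epsilon+e^{-s}.
\]
We have $\frac12\sum_\pm F(\omega_\pm)=F(\bar\omega)+\chi$ and
$\frac12\sum_\pm F(\Phi_*\omega_\pm)\ge F(\Phi_*\bar\omega)$. Since
$\Delta(\omega_-)\ge0$, it follows that
\[
\tfrac12\Delta(\omega)\le\Delta(\bar\omega)+\chi
\le\Delta(\xi^2)+C|B|\eta+(s+1)\eta+e^{-s}.
\]
This proves the claim. \fine

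\section{Erasing a region}\label{sect-erase}

We now add up the local estimates. The layered circuit below is of the type used
by Brand\~ao and Kastoryano \cite{BK} to prepare Gibbs states.

\begin{proposition}\label{prop-erase}
There are a constant $C_0$ and a number $1\le\kappa\le(\log n)^C$ with the
following property. For every $W\subseteq\Lambda$ there is a $\rho$-preserving
Markov map $\Cc$ such that $\Cc\approx\Ex_W\Cc$ and, for all states $\omega$,
\begin{equation}\label{eq-erase}
F(\omega)\le F(\Cc_*\omega)+\kappa\,\D^{W^{C_0\ell}}(a_\omega)+\varepsilon_n .
\end{equation}
\end{proposition}

\dimo Divide $\mathbb Z/N\mathbb Z$ into an even number of intervals, of lengths
between $2^{d+2}\ell$ and $2^{d+3}\ell$. Their products are cells, which we
colour with $2^d$ colours according to parity. Keep only the cells $Q$ meeting
$W$, and put $V_Q=Q^{2^d\ell}$. Let $V_i$ be the union of the $V_Q$ of colour
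$i$, and define
\[
\Cc=\R_s^{V_1}\R_s^{V_2}\cdots\R_s^{V_{2^d}} .
\]
Let $\|a\|\le1$, and let $x\in W$ lie in a cell of colour $i$. By
(\ref{eq-mix}), $\delta_y(\R_s^{V_i}\cdots\R_s^{V_{2^d}}a)$ is negligible for
$|y-x|\le(2^d-1)\ell$. By Lemma \ref{lem-prop}, each further factor preserves
this property with the radius reduced by $\ell$. So $\delta_x(\Cc a)$ is
negligible, and $\Cc\approx\Ex_W\Cc$.

List the cells $Q_1,\dots,Q_J$ by increasing colour. Let $\Psi_j$ be the predual
of $\exp(s\sum_{x\in V_{Q_j}}\K_{x,\ell})$. It is negligibly close to the
$\rho$-preserving channel $\R^{V_{Q_j}}_{*s}$. The set $X_j=(V_{Q_j})^{2\ell}$
contains the support of $\Psi_j$ and of every term of $H$ meeting that support.
The sets $X_j$ of one colour are disjoint, so
$\Cc_*\omega\approx\Psi_J\cdots\Psi_1\omega$. With
$\Delta_j(\omega)=F(\omega)-F(\Psi_j\omega)$ we obtain
\[
F(\omega)-F(\Cc_*\omega)\le\sum_j\Delta_j(\Psi_{j-1}\cdots\Psi_1\omega)+\varepsilon_n .
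\]

Say that $i$ {\em precedes} $j$ if there is a strictly increasing sequence of
indices from $i$ to $j$ in which consecutive sets $X_k$ intersect. Colours
increase strictly along such a sequence. So only boundedly many indices precede
$j$, and their sets lie, with $X_j$, in a ball $B_j$ of radius $C\ell$ centred in
$Q_j$. Let $\Pi_j$ be the ordered product of the corresponding channels.

If $i<k$, and $k$ precedes $j$ while $i$ does not, then $\Psi_i$ and $\Psi_k$
commute. Hence $\Psi_{j-1}\cdots\Psi_1=\Xi_j\Pi_j$, where the channel $\Xi_j$
acts on $\Lambda\setminus X_j$. This channel does not affect the energy part of
$\Delta_j$. By (S) and data processing,
\[
\Delta_j(\Xi_j\Pi_j\omega)\le\Delta_j(\Pi_j\omega)
\le F(\omega)-F(\Psi_j\Pi_j\omega)+\varepsilon_n .
\]
Proposition \ref{prop-local}, applied to the corresponding product of untruncated
maps, bounds this by $(\log n)^C\D^{B_j^\ell}(a_\omega)+\varepsilon_n$. The sets
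$B_j^\ell$ have bounded overlap and lie in $W^{C_0\ell}$ for a suitable $C_0$.
Summing over $j$ gives (\ref{eq-erase}). \fine

For $W=\Lambda$ we have $\Cc_*\omega\approx\Cc_*\rho=\rho$. After multiplying
$\kappa$ by a constant, we find
\begin{equation}\label{eq-lsi}
F(\omega)\le\kappa\,\E(a_\omega)+1 .
\end{equation}
This is much weaker than the logarithmic Sobolev inequalities of Ref.~\cite{CDL},
but it holds under (H) and is sufficient for us.

Let $(\phi_j)_{j\ge0}$ be an orthonormal basis for $\langle\cdot,\cdot\rangle$
made of self-adjoint eigenvectors of $-\Ll$. We take $\phi_0=1$ and denote the
eigenvalues by $0=\mu_0<\mu_1\le\mu_2\le\dots$, so that $\mu_1=\lambda_N$.

\begin{proposition}\label{prop-spectral}
There is $0\le\tau_N\le(\log n)^C$ such that
\[
\sum_{j\ge1}e^{-2\mu_jt}\|\phi_j\|^2\le e^{-2\lambda_N(t-\tau_N)}
\qquad\hbox{for all }t\ge\tau_N .
\]
In particular, $\|\phi_1\|\le e^{\lambda_N\tau_N}$.
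\end{proposition}

\dimo We begin with Gross' argument, as in Refs.~\cite{OZ,KT}. Let $f=f_\omega$
with $\omega$ faithful. Let $\omega_{t,z}$ be the state proportional to
$(\rho^{z/2}\T_t(f)\rho^{z/2})^{1/z}$. Differentiation gives
\[
\frac{\partial}{\partial z}\log\|\T_tf\|_{1/z}=-F(\omega_{t,z}),\qquad
\frac{\partial}{\partial t}\log\|\T_tf\|_{1/z}=-g(z),
\]
where $g$ is the function of Lemma \ref{lem-harnack} for $\Ll$ and
$\omega_{t,z}$. Choose $z(t)=1-e^{t/\kappa}/n$. Since $\|f\|_1=1$ and $F\le Cn$,
the first identity gives $\|f\|_{1/z(0)}\le C$. While $z(t)\ge1/2$, Lemma
\ref{lem-harnack}.1 and (\ref{eq-lsi}) give
\[
\frac{d}{dt}\log\|\T_tf\|_{1/z(t)}
\le\frac{1-z}{\kappa}\big(F(\omega_{t,z})-\kappa\E(a_{\omega_{t,z}})\big)\le-z'(t).
\]
Thus, for $\tau\ge\kappa\log(n/2)$ and, by continuity, for every state $\omega$,
\begin{equation}\label{eq-ultra}
\sum_je^{-2\mu_j\tau}\omega(\phi_j)^2=\|\T_\tau f_\omega\|_2^2\le C .
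\end{equation}
In particular $\|\phi_j\|^2\le Ce^{2\mu_j\tau}$.

To count the eigenvalues we double each spin. Let a bar denote complex
conjugation in a product basis. The families
$\Ll_x\otimes\id+\id\otimes\bar\Ll_x$ and $\K_x\otimes\id+\id\otimes\bar\K_x$
satisfy (H) for the Gibbs state $\rho\otimes\bar\rho$. Indeed, the comparison of
forms is an operator inequality, and (\ref{eq-mix}) is a completely bounded
estimate. So (\ref{eq-ultra}) holds for both systems with some
$\tau\le(\log n)^C$. The vector state
$\Omega(a\otimes\bar b)=\tr(\rho^{1/2}a\rho^{1/2}b^*)$ takes the value $1$ on
each eigenvector $\phi_j\otimes\bar\phi_j$. Hence $\sum_je^{-4\mu_j\tau}\le C$.
For $t\ge3\tau$ we conclude that
\[
\sum_{j\ge1}e^{-2\mu_jt}\|\phi_j\|^2
\le C\sum_{j\ge1}e^{-2\mu_j(t-3\tau)}e^{-4\mu_j\tau}\le Ce^{-2\lambda_N(t-3\tau)} .
\]
By Lemma \ref{lem-gap} we can take $\tau_N=3\tau+C$. \fine

\section{Quantum cutoff}\label{sect-cutoff}

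We compare $\Lambda_N$ with independent copies of a much smaller torus
$\Lambda_m$. Fix a constant $A$ such that $(\log n)^A\ge\kappa\ell s^2$ for large
$N$, and let
\begin{equation}\label{eq-m}
(\log n)^A\le m\le(\log n)^{3A}.
\end{equation}
The symbols $s$, $\ell$, $\kappa$, $\varepsilon_n$ always refer to the large
torus. Note that $\tau_m\le(\log\log n)^C$.

Let $Q_1,\dots,Q_J\subseteq\Lambda_N$ be disjoint boxes with sides at most $m$.
Let $U$ be the set of sites $x$ such that $B(x,2\ell)$ lies in one of them. Embed
each box in its own copy of $\Lambda_m$. On these $J$ copies consider the product
semigroup, with invariant state $\rho^\circ=\rho_m^{\otimes J}$. Given a state
$\omega$ on $\Lambda_N$, extend its marginal on $\bigcup_jQ_j$ in any way to a
state $\widetilde\omega$ on the $J$ copies, and denote its evolution by
$\widetilde\omega_t$.

\begin{lemma}\label{lem-boxes}
The following properties hold:
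\begin{enumerate}
\item for $t\le s$, the marginals of $\omega_t$ and $\widetilde\omega_t$ on $U$
are negligibly close;
\item for $t\ge\tau_m$, with density and norm taken relative to $\rho^\circ$,
\[
\log\|f_{\widetilde\omega_t}\|_2^2\le ne^{-2\lambda_m(t-\tau_m)};
\]
\item the marginals of $\rho$ and $\rho^\circ$ on $U$ are negligibly close.
\end{enumerate}
\end{lemma}

\dimo (1) The generator $\G=\sum_{y\in U^\ell}\Ll_{y,\ell}$ acts on
$\bigcup_jQ_j$, and by homogeneity it is the same in both systems. For
$a\in\A_U$,
\[
\T_ta-e^{t\G}a=\int_0^te^{(t-u)\G}(\Ll-\G)\T_ua\,du .
\]
The terms with $y\in U^\ell$ are bounded by $\varepsilon_n\|a\|$ by Definition
\ref{def-sampler}, and the others by Lemma \ref{lem-prop}. The same completely
bounded estimate holds on each small torus, hence on their product.

(2) Expanding in the product eigenbasis of the small tori, we find
\[
\|f_{\widetilde\omega_t}\|_2^2
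=\sum_{j_1,\dots,j_J}e^{-2t(\mu_{j_1}+\dots+\mu_{j_J})}\,
\widetilde\omega(\phi_{j_1}\otimes\dots\otimes\phi_{j_J})^2
\le\Big(\sum_{j\ge0}e^{-2\mu_jt}\|\phi_j\|^2\Big)^J .
\]
Now use Proposition \ref{prop-spectral} on $\Lambda_m$, and $J\le n$.

(3) Take $\omega=\rho$ and $t=s$ in (1) and (2), and recall that
$\|\widetilde\omega_t-\rho^\circ\|_{\rm tr}^2\le\|f_{\widetilde\omega_t}\|_2^2-1$.
\fine

We can now pass from the boxes to the whole torus.

\begin{proposition}\label{prop-upper}
Let $0\le u\le\log n$ and $t_1=(\log n)/(2\lambda_m)+\tau_m+u$. Then, for every
state $\omega$,
\[
F(\omega_{t_1+1})\le e^{-2\lambda_mu}+\varepsilon_n .
\]
\end{proposition}

\dimo We may assume that $\omega$ is faithful. Let $t\in[t_1,t_1+1]$; then
$t\le s$. Partition $\Lambda_N$ into boxes with sides between $m/3$ and $m$, and
put $W=\Lambda_N\setminus U$. Then $|W^{C_0\ell}|\le Cn\ell/m$. By
(\ref{eq-average}), (\ref{eq-m}) and Lemma \ref{lem-harnack}.1, we can translate
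the partition, in a way depending on $t$, so that
\begin{equation}\label{eq-corridor}
\kappa\,\D^{W^{C_0\ell}}(a_{\omega_t})\le\frac1s\,\E(a_{\omega_t})
\le-\frac1s\,\frac{d}{dt}F(\omega_t).
\end{equation}

Let $\Cc$ be the map of Proposition \ref{prop-erase}. We claim that
\begin{equation}\label{eq-claim}
F(\Cc_*\omega_t)\le e^{-2\lambda_mu}+\varepsilon_n .
\end{equation}
Regard $\N=\Ex_W\Cc$ as a Markov map from $\A$ into the algebra of the $J$ small
tori, which contains $\A_U$. Put $\widehat\omega=\N_*\widetilde\omega_t$ and
$\widehat\rho=\N_*\rho^\circ$. The state $\widehat\rho$ is faithful, being the
image under $\Cc_*$ of a faithful state. By Lemma \ref{lem-boxes},
$\widehat\omega\approx\Cc_*\omega_t$ and $\widehat\rho\approx\rho$. With
$Y=\log\widehat\rho-\log\rho$ we have
\[
F(\widehat\omega)=D(\widehat\omega\|\widehat\rho)+\widehat\omega(Y).
\]
The first term is at most
$D(\widetilde\omega_t\|\rho^\circ)\le e^{-2\lambda_mu}$ by Lemma
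\ref{lem-boxes}.2. For the second, the Cauchy--Schwarz and Kadison--Schwarz
inequalities give
\[
\widehat\omega(Y)^2\le\|f_{\widetilde\omega_t}\|_2^2\,\rho^\circ\big(\N(Y)^2\big)
\le e\,\widehat\rho(Y^2).
\]
For $p,r\in(0,1]$ one has
$\sqrt p\,|\log(p/r)|\le(2+|\log r|)\,|\sqrt p-\sqrt r|$. Apply this to the
matrix elements of $Y\widehat\rho^{1/2}$ between eigenbases of $\rho$ and
$\widehat\rho$. By the Powers--St\o rmer inequality,
\[
\widehat\rho(Y^2)\le Cn^2\,\tr\big((\widehat\rho^{1/2}-\rho^{1/2})^2\big)
\le Cn^2\|\widehat\rho-\rho\|_{\rm tr},
\]
which is negligible. This proves (\ref{eq-claim}).

Combining (\ref{eq-erase}), (\ref{eq-corridor}) and (\ref{eq-claim}), we obtain
\[
\frac{d}{dt}F(\omega_t)\le-s\big(F(\omega_t)-e^{-2\lambda_mu}-\varepsilon_n\big),
\qquad t_1\le t\le t_1+1 .
\]
Since $F(\omega_{t_1})\le Cn$ and $ne^{-s}$ is negligible, integration gives the
result. \fine

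The worst-case distance from equilibrium is
\[
d_N(t)=\tfrac12\sup_\omega\|\omega_t-\rho\|_{\rm tr}.
\]

\begin{proposition}\label{prop-lower}
If $u\ge0$ and $t=(\log n)/(2\lambda_m)-\tau_m-u\ge0$, then
\[
d_N(t)\ge1-Cm^de^{-2\lambda_mu}-\varepsilon_n .
\]
\end{proposition}

\dimo We first work on $\Lambda_m$ and localise the eigenvector $\phi=\phi_1$.
Let $W$ be the complement of a cube of side $m-4\ell$, and let $V=W^\ell$. By
(\ref{eq-average}) and Lemma \ref{lem-gap} we can place the cube so that
$\D^V(\phi)\le C\ell/m$. Then
\[
\langle\phi,\R^V_s\phi\rangle\ge1-s\D^V(\phi)\ge3/4 .
\]
Put $a=\Ex_W\R_s^V\phi$ and $b=a-\rho_m(a)$. Since
$\|\phi\|\le e^{\lambda_m\tau_m}\le n$, inequality (\ref{eq-mix}) shows that
$\|a-\R^V_s\phi\|$ is negligible. So $b$ is self-adjoint, is supported in the
cube, and satisfies
\[
\rho_m(b)=0,\qquad\|b\|\le2e^{\lambda_m\tau_m},\qquad
\|\T_tb\|\ge\langle\phi,\T_tb\rangle\ge e^{-\lambda_mt}/2 .
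\]
Choose a state $\omega^0$ on $\Lambda_m$ such that $\eta=\omega^0(\T_tb)$ has
modulus at least $e^{-\lambda_mt}/2$.

Now take $J=\lfloor N/m\rfloor^d$ disjoint cubes of side $m$ in $\Lambda_N$.
Identify each of them with $\Lambda_m$ in such a way that the copy $b_j$ of $b$
belongs to $\A_U$. Let $\omega$ extend $(\omega^0)^{\otimes J}$, and put
$\bar b=J^{-1}\sum_jb_j$. By Lemma \ref{lem-boxes}, the distributions of $\bar b$
in the states $\omega_t$ and $\rho$ are negligibly close, in total variation, to
those of averages of $J$ independent variables. These variables are bounded by
$\|b\|$ and have means $\eta$ and $0$ respectively. Chebyshev's inequality,
applied to the spectral projection $\{|\bar b|\ge|\eta|/2\}$, gives
\[
1-d_N(t)\le\frac{8\|b\|^2}{J\eta^2}+\varepsilon_n
\le\frac{Cm^d}{n}\,e^{2\lambda_m(t+\tau_m)}+\varepsilon_n .
\]
This is the stated bound. \fine

The two bounds lead to our main result. The argument for the convergence of the
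gaps is borrowed from Ref.~\cite{LS}.

\begin{theorem}\label{th-cutoff}
Assume {\rm(H)}. Then $\lambda_N$ converges to a limit $\lambda\in(0,\infty)$.
Moreover, there is a constant $C$ such that the times
\[
t_\pm=\frac{\log n}{2\lambda}\pm(\log\log n)^C
\]
satisfy, as $N\to\infty$,
\[
d_N(t_-)\to1,\qquad d_N(t_+)\to0,\qquad\sup_\omega D(\omega_{t_+}\|\rho)\to0 .
\]
\end{theorem}

\dimo Take $u=(\log\log n)^2$ in Propositions \ref{prop-upper} and
\ref{prop-lower}. Both $d_N(t)$ and $F(\omega_t)$ are non-increasing in $t$.
Hence, by Pinsker's inequality, the three limits hold with $\lambda_m$ in place
of $\lambda$, uniformly for $m$ in the range (\ref{eq-m}). For any two values
$m,m'$ in this range it follows that
\[
|\lambda_m^{-1}-\lambda_{m'}^{-1}|\le4(\log\log n)^C/\log n .
\]
Given a large $m$, choose the largest $N$ with $(\log n)^A\le m$. The range
(\ref{eq-m}) then contains $[m,m^2]$, so
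\[
|\lambda_m^{-1}-\lambda_{m'}^{-1}|\le(\log m)^Cm^{-1/A}\qquad\hbox{for }m\le m'\le m^2 .
\]
Summing along $m,m^2,m^4,\dots$, we see that $\lambda_m^{-1}$ converges, with an
error of the same form. The limit $\lambda^{-1}$ is positive and finite by Lemma
\ref{lem-gap}. Finally, for $m=\lceil(\log n)^A\rceil$ we have
$|\lambda_m^{-1}-\lambda^{-1}|\log n\le(\log\log n)^C$. \fine

\section{Gaussian generators and high temperature}\label{sect-gauss}

It remains to verify (H). We first solve the relations (\ref{eq-FU}) for a
prescribed jump, as in Refs.~\cite{CKG,DLL}. Let
$\sigma_t(b)=\rho^{it}b\rho^{-it}$ be the modular group. For $v=v^*\in\A$ put
\begin{equation}\label{eq-LK}
L=\rho^{1/4}v\rho^{-1/4},\qquad
K=-\int_0^\infty\frac{(\sigma_t-\sigma_{-t})(L^*L)}{\sinh2\pi t}\,dt,\qquad
G=-\tfrac12L^*L-iK,
\end{equation}
and let $\Ll[v](a)=G^*a+L^*aL+aG$. For each $a\in\A$ define a seminorm $p_a$ on
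$\A$ by
\[
p_a(b)^2=\int_{\mathbb R}\frac{\|[\sigma_t(b),a]\|_2^2}{\cosh2\pi t}\,dt .
\]
A change of variable shows that
\begin{equation}\label{eq-shift}
e^{-\pi|t|}p_a(b)\le p_a(\sigma_t(b))\le e^{\pi|t|}p_a(b).
\end{equation}
The following formula for the Dirichlet form is known; see Refs.~\cite{VW,CR}.

\begin{lemma}\label{lem-form}
The map $\Ll[v]$ generates a QMS, is self-adjoint for
$\langle\cdot,\cdot\rangle$, and satisfies $-\langle a,\Ll[v]a\rangle=p_a(v)^2$.
\end{lemma}

\dimo Write $b=\sum_\nu b_\nu$ with $\sigma_t(b_\nu)=e^{i\nu t}b_\nu$. We have
\[
\int_0^\infty\frac{\sin\nu t}{\sinh2\pi t}\,dt=\frac{\tanh(\nu/4)}4,\qquad
\int_{\mathbb R}\frac{e^{i\nu t}}{\cosh2\pi t}\,dt=\frac1{2\cosh(\nu/4)} .
\]
Hence $G=-\rho^{1/4}P\rho^{-1/4}$, where
$P=\int\sigma_t(L^*L)(\cosh2\pi t)^{-1}dt$ is self-adjoint. Thus (\ref{eq-FU})
holds. On $\xi=\rho^{1/4}a\rho^{1/4}$ the generator acts as
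$\xi\mapsto v\xi v-P\xi-\xi P$, which is self-adjoint for the Hilbert--Schmidt
product.

Next, $\rho^{1/4}[v,a]\rho^{1/4}=L\xi-\xi L^*$, so
\[
\|[v,a]\|_2^2=\tr\big(\xi^*(L^*L\xi+\xi L^*L-L\xi L-L^*\xi L^*)\big).
\]
Here $L\xi L+L^*\xi L^*=\sum_{\nu,\nu'}2\cosh((\nu+\nu')/4)\,v_\nu\xi v_{\nu'}$.
Replacing $v$ by $\sigma_t(v)$ and integrating, we get
$p_a(v)^2=\tr(\xi^*(P\xi+\xi P-v\xi v))$. \fine

Fix a Hilbert--Schmidt orthonormal basis of $M_q(\mathbb C)$ made of self-adjoint
matrices, and let $A_{x,k}$ be its copy at the site $x$.

\begin{definition}
Let $\gamma$ be a centred Gaussian density on $\mathbb R$, and let $\vartheta$ be
a centred Gaussian measure or the unit mass at $0$, both independent of $\beta$.
The {\em Gaussian sampler} is
\[
\Ll_x=\sum_k\int\Ll[\sigma_t(v_{x,k})]\,\vartheta(dt),\qquad
v_{x,k}=\int\gamma(t)\sigma_t(A_{x,k})\,dt .
\]
\end{definition}

When $\vartheta$ is the unit mass, this is the generator of Ref.~\cite{DLL} with
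a Gaussian weight. In general, the coefficient of the jump term for the
frequencies $\nu,\nu'$ is
\[
\exp\big((\nu+\nu')/4-c_1(\nu+\nu')^2-c_2(\nu-\nu')^2\big),\qquad0<c_1\le c_2 .
\]
For $c_1<c_2$ we obtain, up to a constant factor, the generator of
Ref.~\cite{CKG} with Gaussian transition weight.

For $b\in\A_X$, let $\sigma^{X,r}_t(b)$ be defined like $\sigma_t(b)$, with
$H_{X^r}$ in place of $H$ if $r\ge1$, and with $0$ in place of $H$ if $r=0$. The
Lieb--Robinson bound \cite{NOS} says that for every $\theta>0$ there is
$C_\theta$, independent of $\beta$, such that
\begin{equation}\label{eq-LR}
\|\sigma_t(b)-\sigma_t^{X,r}(b)\|\le C_\theta|X|\,\|b\|\,
\min\big\{1,(e^{C_\theta\beta|t|}-1)e^{-\theta r}\big\}.
\end{equation}

\begin{lemma}\label{lem-gauss}
The Gaussian sampler is a homogeneous sampler for every $\beta$, with
$\Ll_{x,0}=-q\partial_x$. For small $\beta$ we have
$\|\Ll_x-\Ll_{x,r}\|_\cb\le C\beta e^{-r}$, with $C$ independent of $\beta$.
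\end{lemma}

\dimo The jump associated with $v_{x,k}$ is
$\int\gamma(t+i/4)\sigma_t(A_{x,k})\,dt$. Insert this in (\ref{eq-LK}). Each term
of $\Ll_x(a)$ becomes an integral of a product of $a$, $\sigma_{t_1}(A_{x,k})$
and $\sigma_{t_2}(A_{x,k})$, against a scalar kernel depending only on $\gamma$
and $\vartheta$. The kernels remain integrable after multiplication by
$e^{|t_1|+|t_2|}$. For $K$ this is so because $2<2\pi$ and because the difference
of the two translated Gaussians cancels the singularity at $t=0$.

Define $\Ll_{x,r}$ by the same integrals with $\sigma^{\{x\},r}$ in place of
$\sigma$. It generates a QMS acting on $B(x,r)$ and does not depend on $N$ for
$r\le N/4$. Moreover $\Ll_{x,0}(a)=\sum_kA_{x,k}aA_{x,k}-qa=-q\partial_xa$. For
$\theta=1$, the minimum in (\ref{eq-LR}) is at most $e^{|t|-cr}$, with
$c=\min(1,1/(C_1\beta))$. If $C_1\beta\le1$, it is at most $C_1\beta e^{|t|-r}$.
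Integration against the kernels proves both estimates. \fine

Local mixing follows from a condition of Dobrushin type. This use of the
seminorms $\delta_x$ goes back to Majewski and Zegarli\'nski \cite{MZ} and was
applied to Gibbs samplers in Ref.~\cite{RFA}.

\begin{lemma}\label{lem-Dob}
Let $(\K_y)$ be a sampler. Suppose that there are constants $\alpha,R>0$ and sets
$Y_x\subseteq B(x,R)$ such that, for all $x$ and $a$,
\begin{equation}\label{eq-Dob}
\Big\|\alpha\,\partial_xa+\sum_{y\in Y_x}\partial_x\K_ya\Big\|
+\sum_{y\notin Y_x}\|[\partial_x,\K_y]a\|\le\sum_zc_{xz}\delta_z(a),
\end{equation}
where $0\le c_{xz}\le Ce^{-c|x-z|}$ and $\sum_zc_{xz}\le\alpha/2$. Then the
sampler is locally mixing.
\end{lemma}

\dimo Choose $\theta>0$ such that $\sum_zc_{xz}e^{\theta|x-z|}\le\alpha$. Let
$\|a\|\le1$, $a_t=\exp(t\K^V)a$ and $r_x=\dist(x,\Lambda\setminus V)$. If
$r_x>R$, the derivative of $\partial_xa_t$ is
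$(\K^{V\setminus Y_x}-\alpha)\partial_xa_t$ plus a remainder bounded by
(\ref{eq-Dob}). Hence
\[
\delta_x(a_t)\le2e^{-\alpha t}+\int_0^te^{-\alpha(t-u)}\sum_zc_{xz}\delta_z(a_u)\,du .
\]
If $r_x\le R$, we use $\delta_x(a_t)\le2$. The function
$2e^{-\alpha t/2}+2e^{\theta(R-r_x)}$ satisfies the opposite inequalities in both
cases. By Gronwall's lemma it dominates $\delta_x(a_t)$. \fine

\begin{theorem}\label{th-high}
In every dimension there is $\beta_0>0$ such that the Gaussian sampler is locally
mixing for $\beta\le\beta_0$. In particular, the conclusions of Theorem
\ref{th-cutoff} hold.
\end{theorem}

\dimo Take $\K=\Ll$, $Y_x=\{x\}$ and $\alpha=q$. The maps
$\Ll_{y,0}=-q\partial_y$ contribute nothing to the left-hand side of
(\ref{eq-Dob}). The difference $\Ll_{y,r}-\Ll_{y,r-1}$ has norm at most
$C\beta e^{-r}$ and, by (\ref{eq-osc}), contributes to $c_{xz}$ only when
$x,z\in B(y,r)$. So we can take $c_{xz}=C\beta e^{-|x-z|/4}$, and Lemma
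\ref{lem-Dob} applies for small $\beta$. \fine

\section{Case $d=1$}\label{sect-chain}

Let now $d=1$, and let $\beta$ be arbitrary. We use (\ref{eq-FU}) to construct a
locally mixing sampler that updates long intervals. Block updates of
Dobrushin--Shlosman type, built differently, were used for rapid mixing of chains
by Rouz\'e and Stilck Fran\c ca \cite{RF}.

Let $I$ be an interval of $M$ sites, with $M$ much smaller than $N$, and let $Z$
be the set of its two ends. Let $\zeta$ be the Gibbs state of $H_I$ on $\A_I$,
and put
\[
E=e^{-\beta H/4}e^{\beta(H_I+H_{\Lambda\setminus I})/4}.
\]
We use two known results, in which the constants do not depend on $M$.

\medskip\noindent
{\bf (A)} (Araki \cite{Araki}; see also Ref.~\cite{BCP}.) {\em For a one-site
operator $b$ we have $\|\rho^{\pm1/4}b\rho^{\mp1/4}\|\le C\|b\|$. The operators
$E$ and $E^{-1}$ have norm at most $C$ and lie within $Ce^{-cr}$ of $\A_{Z^r}$.}
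These estimates do not require translation invariance. They apply to the ring
after folding it into a chain, with the two ends of $I$ facing each other.

\medskip\noindent
{\bf (B)} (Bluhm, Capel and P\'erez-Hern\'andez \cite{BCP}.) {\em If
$X,Y\subseteq I$ lie on opposite sides of an interval of $r$ sites, the marginals
of $\zeta$ satisfy
$\|\zeta_{X\cup Y}-\zeta_X\otimes\zeta_Y\|_{\rm tr}\le Ce^{-cr}$.}

\medskip
Let $(e_j)$ be a Hilbert--Schmidt orthonormal basis of $\A_I$ made of
self-adjoint matrices. Put $w=\lceil M^{1/4}\rceil$ and define
\[
\M_I=\sum_j\Ll[\zeta^{1/4}e_j\zeta^{1/4}],\qquad\Phi_I=\exp(w\M_I).
\]
By Lemma \ref{lem-form}, $\Phi_I$ is a Markov map equal to its symmetric dual. We
denote by $\epsilon_M$ any quantity bounded by $CM^Ce^{-cw}$, with $C,c$
independent of $M$.

\begin{lemma}\label{lem-block}
For large $M$ there are Markov maps $\Phi_r$ acting on $I^r$ such that:
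\begin{enumerate}
\item $\|\Phi_I-\Phi_r\|_\cb\le Cwe^{-cr}$, with $C,c$ independent of $M$;
\item $\|\partial_x\Phi_w\|_\cb\le\epsilon_M$ for $x\in I\setminus Z^w$;
\item $\|\partial_x\Phi_w\Ex_{Z^{2w}}\|_\cb\le\epsilon_M$ for $x\in Z^w$.
\end{enumerate}
\end{lemma}

\dimo The jumps of $\M_I$ are $E\zeta^{1/2}e_jE^{-1}$. Its completely positive
part is therefore
\[
\J(a)=(E^{-1})^*\,\Px(E^*aE)\,E^{-1},\qquad\Px(a)=1_I\otimes\tr_I(\zeta a).
\]
In particular $\J(1)\ge\|E\|^{-2}\|E^{-1}\|^{-2}\ge c$. Define $\J_r$ by
replacing $E$ and $E^{-1}$ with approximations $E_r,E_r'\in\A_{Z^r}$ given by
(A). Then $\|\J-\J_r\|_\cb\le Ce^{-cr}$ and $\J_r(1)\in\A_{Z^r}$.

The Hamiltonian part $K$ of $\M_I$ is given by (\ref{eq-LK}), with $\J(1)$ in
place of $L^*L$. Write $\J(1)$ as a telescoping sum of the $\J_r(1)$ and apply
(\ref{eq-LR}) to each term. Since
\[
\int_0^\infty\frac{\min\{1,(e^{Ct}-1)e^{-r}\}}{\sinh2\pi t}\,dt\le Ce^{-cr},
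\]
we find self-adjoint $K_r\in\A_{Z^r}$ with $\|K-K_r\|\le Ce^{-cr}$. Put
\[
G_r=-\tfrac12\J_r(1)-iK_r,\qquad\M_r(a)=G_r^*a+\J_r(a)+aG_r,\qquad
\Phi_r=\exp(w\M_r).
\]
Then 1 follows from Duhamel's formula.

Let $\mathcal S_t(a)=e^{tG_w^*}ae^{tG_w}$. For large $M$ we have $\J_w(1)\ge c$,
so $\|\mathcal S_t\|_\cb\le e^{-ct}$. Moreover,
\begin{equation}\label{eq-Duhamel}
\Phi_w-\mathcal S_w=\int_0^w\mathcal S_t\,\J_w\,e^{(w-t)\M_w}\,dt
=\int_0^we^{(w-t)\M_w}\,\J_w\,\mathcal S_t\,dt .
\end{equation}
For $x\in I\setminus Z^w$ we have $\partial_x\mathcal S_t\J_w=0$, so the first
formula gives 2.

To prove 3, let $a$ be supported outside $Z^{2w}$, with $\|a\|\le1$. The operator
$\Px a$ is supported outside $I^w$. It is thus fixed by $\Phi_w$ and annihilated
by $\partial_x$. It remains to bound $\Phi_wb$, where $b=a-\Px a$. Since $b$
commutes with $\A_{Z^w}$,
\[
\J_w\mathcal S_t(b)=E_w'^*\,\Px(yb)\,E_w',\qquad
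y=E_w^*\mathcal S_t(1)E_w\in\A_{Z^w}.
\]
The operator $\Px(yb)$ depends only on the marginal of $\zeta$ on the union of
$I\cap Z^w$ and $I\setminus Z^{2w}$. By (B), applied on both sides of the middle
interval, this marginal is within $Ce^{-cw}$ of the product of the marginals on
these two sets. For the product state we would get $\Px(y)\Px(b)=0$. Hence
$\|\Px(yb)\|\le Ce^{-cw}$, and the second formula in (\ref{eq-Duhamel}) gives
$\|\Phi_wb\|\le\epsilon_M$. The argument is unchanged on
$\A\otimes M_k(\mathbb C)$. \fine

\begin{proposition}\label{prop-block}
Let $I_y=\{y,\dots,y+M-1\}$ and $\K_y=\Phi_{I_y}-\id$. If $M$ is a sufficiently
large constant, then $(\K_y)$ is a locally mixing sampler.
\end{proposition}

\dimo It is a sampler by Lemma \ref{lem-block}.1. Let $Z_y$ be the set of ends of
$I_y$. We check (\ref{eq-Dob}) with
\[
Y_x=\{y:x\in I_y\setminus Z_y^w\},\qquad\alpha=|Y_x|=M-2w-2 .
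\]
Its left-hand side is at most
\[
\sum_{y\in Y_x}\|\partial_x\Phi_{I_y}a\|+\sum_{y\notin Y_x}\|[\partial_x,\Phi_{I_y}]a\| .
\]
For each $y$ write $\Phi_{I_y}=\Phi_w+\sum_{r>w}(\Phi_r-\Phi_{r-1})$. The $r$-th
difference matters only if $x\in I_y^r$. By (\ref{eq-osc}), all these differences
together contribute at most $C\sum_{r>w}(M+2r)^2we^{-cr}\le\epsilon_M$ to
$\sum_zc_{xz}$.

For the term $\Phi_w$ there are three cases. If $y\in Y_x$, its contribution is
at most $\epsilon_M$ by Lemma \ref{lem-block}.2 and (\ref{eq-osc}). If
$x\notin I_y^w$, it is zero. For the remaining $4w+2$ values of $y$ we have
$x\in Z_y^w$ and
\[
[\partial_x,\Phi_w]=\partial_x\Phi_w\Ex_{Z_y^{2w}}
+\partial_x\Phi_w(\id-\Ex_{Z_y^{2w}})-\Phi_w\partial_x .
\]
By Lemma \ref{lem-block}.3, each of them contributes at most
$\epsilon_M+2|Z_y^{2w}|+1$.

Altogether $\sum_zc_{xz}\le Cw^2+\epsilon_M$, which is less than $\alpha/2$ for
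large $M$. Once $M$ is fixed, $c_{xz}$ decays exponentially in $|x-z|$. Lemma
\ref{lem-Dob} completes the proof. \fine

We can now treat the Gaussian sampler. Comparisons between filtered and strictly
local commutators are also central to Refs.~\cite{BC,CR}.

\begin{theorem}\label{th-chain}
If $d=1$, the Gaussian sampler satisfies {\rm(H)} for every $\beta$. In
particular, the conclusions of Theorem \ref{th-cutoff} hold at every positive
temperature.
\end{theorem}

\dimo Fix $a\in\A$ and put $p_x=\max_kp_a(A_{x,k})$. For $b\in\A_X$, expand $b$
in products of the $A_{x,k}$ and apply the Leibniz rule to $[\sigma_t(b),a]$. By
(A), left and right multiplication by $\sigma_t(A_{x,k})$ are bounded for
$\|\cdot\|_2$, uniformly in $t$. Hence, for a constant $C_2$,
\begin{equation}\label{eq-Leibniz}
p_a(b)\le C_2^{|X|}\|b\|\sum_{x\in X}p_x .
\end{equation}
Let $(\K_y)$ be the sampler of Proposition \ref{prop-block}. The spectral
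theorem, Lemma \ref{lem-form} and (\ref{eq-Leibniz}) give
\[
-\langle a,\K a\rangle\le-w\sum_y\langle a,\M_{I_y}a\rangle\le C\sum_xp_x^2 .
\]
By Lemma \ref{lem-form} and (\ref{eq-shift}),
$\E(a)\ge c\sum_{x,k}p_a(v_{x,k})^2$. It therefore suffices to show that
\begin{equation}\label{eq-filter}
\sum_xp_x^2\le C\sum_{x,k}p_a(v_{x,k})^2 .
\end{equation}

Let $\varphi$ have Fourier transform $e^{-\nu^4}$, and put
$\varphi_R(t)=R\varphi(Rt)$ for $R\ge1$. The quotient of $e^{-(\nu/R)^4}$ by a
Gaussian is entire and decays rapidly in horizontal strips. So
$\varphi_R=\psi_R*\gamma$, where $\psi_R$, like $\varphi$, decays faster than
every exponential. The operator
\[
b_{x,k}=\int\varphi_R(t)\sigma_t(A_{x,k})\,dt=\int\psi_R(t)\sigma_t(v_{x,k})\,dt
\]
then satisfies $p_a(b_{x,k})\le C(R)\,p_a(v_{x,k})$ by (\ref{eq-shift}). Since
$\int\varphi_R=1$, a telescoping sum and (\ref{eq-LR}) give
\[
b_{x,k}-A_{x,k}=\sum_{r\ge1}y_r,\qquad y_r\in\A_{B(x,r)},\qquad
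\|y_r\|\le\eta_Re^{-\theta r}.
\]
Here $\theta$ is arbitrary, and $\eta_R\to0$ as $R\to\infty$ for fixed $\theta$,
by dominated convergence. Choose $e^\theta>2C_2^2$. By (\ref{eq-Leibniz}),
\[
p_x\le C(R)\max_kp_a(v_{x,k})+C\eta_R\sum_z2^{-|x-z|}p_z .
\]
Take $\ell^2$ norms in $x$. For large $R$ the last term is absorbed by the
left-hand side, and (\ref{eq-filter}) follows. \fine

\begin{example}\rm\label{ex-Davies}
Suppose that the $h_x$ commute. Then each $A_{x,k}$ is a sum of boundedly many
eigenvectors $A_\nu$ of the modular group, all supported in $B(x,2r_0)$. A Davies
generator has the jumps $c_\nu e^{\nu/4}A_\nu$, with $c_\nu=c_{-\nu}>0$. It is a
sum of maps $\Ll[v]$, where $v$ runs over multiples of the real and imaginary
parts of the $A_\nu$, and it is a homogeneous sampler. Each $v_{x,k}$ is a fixed
linear combination of these operators. By Lemma \ref{lem-form}, the Davies form
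dominates a multiple of the Gaussian one. So (H) and Theorem \ref{th-cutoff} hold
for Davies generators, at every temperature if $d=1$ and at high temperature for
all $d$.
\end{example}

\begin{remark}\rm
We do not claim that the window in Theorem \ref{th-cutoff} is optimal. For
$d\ge2$ we have verified (H) only at high temperature. We do not know whether
cutoff follows from a logarithmic Sobolev inequality on tori alone.
\end{remark}

\end{document}
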